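\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\D}{\mathbb D}
\newcommand{\W}{\mathcal W}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Bp}{\mathbf B}
\newcommand{\dbar}{\overline\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Bergman Projection on the Worm Domain]{The Exact $L^p$ and Sobolev Range of the Bergman Projection on the Worm Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine all the Sobolev spaces $W^{s,p}$, with $s\ge0$ and $1<p<\infty$, on which the Bergman projection of the smooth Diederich--Forn\ae ss worm domain is bounded. For a worm of total winding $2\mu$, the condition is $\abs{s+1-\frac2p}<\frac{\pi}{2\mu}$. Thus the obstruction found by Kiselman and Barrett is the only one.
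\end{abstract}
\maketitle

\section{Introduction}
\subsection{Results}
This paper gives the exact regularity of the Bergman projection $\Bp$ on the \emph{worm domain}
\[
\W=\left\{(z_1,z_2)\in\mathbb C\times\mathbb C^*:\ \bigl|z_1-e^{i\log\abs{z_2}^2}\bigr|^2<1-\eta(\log\abs{z_2}^2)\right\}.
\]
Here $\mu>0$, and $\eta\ge0$ is any smooth even convex function with zero set $[-\mu,\mu]$. The domain $\W$ is smooth, bounded and pseudoconvex. It is strongly pseudoconvex except along the annulus $\mathcal A=\{z_1=0,\ |\log\abs{z_2}^2|\le\mu\}$ (see \cite{DF,KP1}). Put
\[
\nu=\frac{\pi}{2\mu}.
\]
For non-integer $s$, the space $W^{s,p}$ may be taken to be either the Bessel potential space or the Slobodeckij space. We say that $\Bp$ is bounded on $W^{s,p}(\W)$ if $\norm{\Bp g}_{W^{s,p}}\le C\norm g_{W^{s,p}}$ for all $g\in\mathcal C^\infty(\overline\W)$.

\begin{theorem}\label{thm-bdd}
Let $1<p<\infty$ and $s\ge0$. If $\abs{s+1-\frac2p}<\nu$, then $\Bp$ is bounded on $W^{s,p}(\W)$.
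\end{theorem}

The converse is essentially known \cite{Bar,KP1,BS}. We include a proof, by Barrett's method, in order to cover all the exponents and both endpoints.

\begin{theorem}\label{thm-unbdd}
Let $1<p<\infty$ and $s\ge0$. If $\abs{s+1-\frac2p}\ge\nu$, then $\Bp$ is not bounded on $W^{s,p}(\W)$.
\end{theorem}

\begin{corollary}\label{cor}
(a) If $\nu<1$, then $\Bp$ is bounded on $L^p(\W)$, $1<p<\infty$, exactly when $\frac2{1+\nu}<p<\frac2{1-\nu}$. If $\nu\ge1$, it is bounded for all $1<p<\infty$.

(b) For $s\ge0$, $\Bp$ is bounded on $W^{s,2}(\W)$ exactly when $s<\nu$.

(c) Every open interval whose endpoints are conjugate exponents is the exact range of $L^p$ boundedness of the Bergman projection of some smoothly bounded pseudoconvex domain in $\mathbb C^2$.
\end{corollary}

As far as we know, $\Bp$ had not been shown to be bounded on $L^p(\W)$ for any $p\ne2$. For $\mu=\pi$ the interval in (a) is $(\frac43,4)$, the one in the work of Chakrabarti and Zeytuncu on the Hartogs triangle \cite{CZ}. On $\W$ this interval arises without any boundary singularity.

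\subsection{The Bergman projection}
We list the standard facts that will be used. Let $U$ be a smoothly bounded domain and $d$ the distance to its boundary. Let $\Bp_U$ be the orthogonal projection of $L^2(U)$ onto the subspace $A^2(U)$ of holomorphic functions, and $K_U$ its kernel.

\begin{enumerate}
\item[(F1)] For $F$ holomorphic and an integer $k>s$, we have $\norm F_{W^{s,p}}\asymp\sum_{\abs\gamma\le k}\norm{d^{k-s}\partial^\gamma F}_{L^p}$ (see \cite[Section 4]{JK}).
\item[(F2)] Let $U$ be pseudoconvex and $g\in\mathcal C^\infty(\overline U)$. Then $g-\Bp_Ug=\dbar^*\alpha$ for an $L^2$ form $\alpha$ which is smooth in $U$ and up to each strongly pseudoconvex boundary point \cite{FK}. Also, each $\dbar$-closed $(0,1)$-form smooth on $\overline U$ equals $\dbar f$ for some $f\in\mathcal C^\infty(\overline U)$ \cite{Ko1}.
\item[(F3)] If $U$ is strongly pseudoconvex, then $\Bp_U$ is bounded on $W^{s,p}$ for $s\ge0$ and $1<p<\infty$ \cite{PS}, and $K_U$ is smooth on $\overline U\times\overline U$ off the boundary diagonal \cite{Ke}.
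\item[(F4)] For each $m$ there is $m'$ such that $\abs{\langle F,\psi\rangle}\le C\sup(d^m\abs F)\norm\psi_{\mathcal C^{m'}(\overline U)}$ for $F\in A^2(U)$ \cite{Bel}.
\item[(F5)] On the unit disc $\D$ put $\delta=1-\abs\zeta^2$. For holomorphic $f$ and $\beta\in\mathbb R$ let
\[
[f]_{p,\beta}^p=\int_{\abs\zeta<1/2}\abs f^pdA+\int_\D|f^{(k)}|^p\,\delta^{p(k+1-\beta)-2}dA .
\]
All integers $k\ge0$ with $p(k+1-\beta)>1$ give equivalent norms, and $\abs{\langle f,h\rangle}\le C[f]_{p,\beta}[h]_{p',-\beta}$ for $f,h\in A^2(\D)$ \cite{ZZ}. By (F1), $[f]_{p,s+1-2/p}\asymp\norm f_{W^{s,p}(\D)}$.
\end{enumerate}

\subsection{The worm domain}
Diederich and Forn\ae ss \cite{DF} built $\W$ as a smooth domain whose closure, like that of the Hartogs triangle, can fail to have a Stein neighborhood basis. Following Kiselman's study of a non-smooth version \cite{Ki}, Barrett \cite{Bar} proved that $\Bp$ is unbounded on $W^{s,2}$ for $s\ge\nu$. Christ \cite{Ch2} then showed that $\Bp$ does not preserve $\mathcal C^\infty(\overline\W)$. The $L^p$ and $W^{s,p}$ forms of Barrett's obstruction are in \cite{KP1,BS}.

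Less was known in the positive direction. Krantz and Peloso \cite{KP2} found the exact $L^p$ range for non-smooth model worms, where the kernel can be computed. For $\W$ itself, the theorem of Berndtsson and Charpentier \cite{BC} and Liu's value $\nu/(1+\nu)$ of the Diederich--Forn\ae ss index \cite{Liu} give boundedness on $W^{s,2}$ for $s<\frac{\nu}{2(1+\nu)}$. See also Kohn's quantitative estimates \cite{Ko2}.

Our proof does not estimate the kernel of $\W$. The slices $z_2=\text{const}$ are round discs. After we project in each slice, $\dbar$ and its adjoint both act through infinitesimal M\"obius transformations. The resulting Laplacian has a real principal part and a real drift, so it can be tested against $\phi\abs\phi^{p-2}$. Differentiating many times along the slices multiplies its potential by a large constant. The problem then reduces to finding two positive supersolutions. One produces the threshold $\nu$, and the other handles the points of infinite type on the edge of $\mathcal A$.

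Several ingredients come from earlier work. Bundles of Bergman spaces and their curvature are studied in \cite{Be2}. Comparison of $\dbar\,\dbar^*$ with a Schr\"odinger operator is used in one variable in \cite{Be1,Ch1}. A Dirichlet problem on $[-\mu,\mu]$ is central to \cite{Ch2}. The diagonal of a one-dimensional Green function serves as a length scale in \cite{DH}.

Section~\ref{sec-unbdd} proves Theorem~\ref{thm-unbdd}. Section~\ref{sec-model} contains the main estimate, for a bundle of discs over a torus. Section~\ref{sec-main} transfers it to $\W$, and Section~\ref{sec-cor} derives Corollary~\ref{cor}.

\section{Proof of Theorem~\ref{thm-unbdd}}\label{sec-unbdd}
Write $z_2=e^{(t+i\sigma)/2}$ with $\sigma\in\mathbb R/4\pi\mathbb Z$, and let $\beta=s+1-\frac2p$. Multiplication by $z_2/2$ intertwines $\Bp$ with the Bergman projection for the measure $dA(z_1)\,dt\,d\sigma$. In this section $\Bp$ denotes the latter. Suppose that it is bounded on $W^{s,p}$.

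The image of $\W$ under $z_1\mapsto\lambda z_1$ is
\[
\W_\lambda=\{2\Re(z_1e^{-it})>\abs{z_1}^2/\lambda+\lambda\eta(t)\}.
\]
It lies in $\W^*=\{\Re(z_1e^{-it})>0,\ \eta(t)<1\}$, where $w=\log z_1$ has a branch with $\abs{\Im w-t}<\pi/2$. As $\lambda\to\infty$, the indicator function of $\W_\lambda$ tends almost everywhere to that of $\W'=\W^*\cap\{\abs t<\mu\}$. Moreover $\W_\lambda$ eventually contains each compact subset of $\W'$.

Take $g\in\mathcal C_c^\infty(\W')$ independent of $\sigma$. Along a subsequence, $\Bp_{\W_\lambda}g$ converges to some $F\in A^2(\W')$, locally uniformly in $\W'$ and, after extension by zero, weakly in $L^2(\W^*)$. The function $F$ is independent of $\sigma$, and $F-g\perp A^2(\W^*)$. Hence $F=e^{-w}f(w)$, where $f$ is holomorphic for $\abs{\Im w}<\mu+\pi/2$ and square integrable on horizontal lines.

Write $f(w)=\int\hat f(\xi)e^{i\xi w}d\xi$. Test $F-g$ against the functions $e^{-w}\int\psi(\xi)e^{i\xi w}d\xi$ with $\psi\in\mathcal C_c^\infty(\mathbb R)$. Plancherel's theorem gives, with a constant $c>0$,
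\begin{equation}\label{eq-fhat}
\hat f(\xi)=\frac{c\,\xi^2E(\xi)}{\sinh(\pi\xi)\sinh(2\mu\xi)},\qquad E(\xi)=\int g\,e^{-(1+i\xi)\overline w}.
\end{equation}
The function $E$ is entire. We choose $g\ge0$ concentrated near $w=0$, so that $E(\pm i\nu)\ne0$.

The function $g(\lambda z_1,t)$ has $W^{s,p}(\W)$ norm $O(\lambda^{s-2/p})$. Apply (F1) to its projection. Keep only the derivative $\partial_{z_1}^k$ and the region where $\abs{z_1}$, $\abs t$ and $\abs{\Im w}$ are small, in which $d\asymp\abs{z_1}$. We have $\partial_{z_1}^kF=z_1^{-k-1}f_k(w)$, where $f_k=(\partial_w-1)\cdots(\partial_w-k)f$. Rescaling and Fatou's lemma show that $e^{-\beta w}f_k(w)$ is in $L^p$ of a strip around the real axis. By subharmonicity, $e^{-\beta x}f_k(x)\in L^p(\mathbb R)\cap L^\infty(\mathbb R)$. Also $f_k\in L^2(\mathbb R)$.

Suppose that $\beta\ge\nu$. Then $\hat f_k(\xi)=(i\xi-1)\cdots(i\xi-k)\hat f(\xi)$ extends holomorphically to $-\beta<\Im\xi<0$. By H\"older's inequality it is $O((\beta+\Im\xi)^{-1/p'})$ near the lower edge of this strip. So it has no pole at $-i\nu$. This contradicts \eqref{eq-fhat}: the polynomial factor can vanish at $-i\nu$ only if $\nu$ is an integer, and then its zero is simple while that of the denominator is double. If $\beta\le-\nu$, the same argument applies to the pole at $i\nu$. \qed

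\section{Weighted $L^p$-regularity on a bundle of discs}\label{sec-model}

\subsection{The operators}
A dot denotes $\partial_t$, and a prime on a function of $\zeta$ denotes $\partial_\zeta$.

We first make $\eta$ periodic. Fix $a\in(\mu,\mu+1)$ such that $\ddot\eta+\eta<\frac14$ on $[0,a]$. Choose a smooth function $m\le\frac14$ on $[0,\infty)$ which equals $\ddot\eta+\eta$ on $[0,a]$, is positive on $(\mu,\infty)$, and is constant on $[\mu+1,\infty)$. The function $\int_0^t\sin(t-r)m(r)\,dr$ equals $\eta$ on $[0,a]$. After $\mu$ it increases up to a first critical point $t_1\in(\mu+\frac\pi2,\mu+1+\pi]$. It stays below $\frac34$ until then, and it is symmetric about $t_1$ near $t_1$. So it extends from $[0,t_1]$ to a smooth even function of period $2t_1$.

\emph{In this section $\eta$ denotes this periodic function.} Let
\[
M=(\mathbb R/2t_1\mathbb Z)\times(\mathbb R/4\pi\mathbb Z)\times\D,
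\]
with coordinates $(t,\sigma,\zeta)$ and measure $d\mathfrak m=\delta^{-2}\,dt\,d\sigma\,dA(\zeta)$. All integrals over $M$ are taken with respect to $\mathfrak m$.

Put $R=\sqrt{1-\eta}$, $\rho=\dot R/R$, $b=\frac{1+2i\rho}{2R}$, and
\[
P=\frac{i(1+\zeta^2)}{2R}-i\zeta,\qquad Q=\frac{1-\zeta^2}{2R}+i\rho\zeta,\qquad \Theta=i(\dot Q+PQ'-QP').
\]
Multiplying out, we find
\[
\Theta=\ell\zeta-\overline b\,\bigl(\zeta-b/\abs b\bigr)^2,\qquad\text{where }\ \ell=R^{-2}-\dot\rho-2\abs b .
\]
Since $-\dot\rho=\frac{\ddot\eta}{2R^2}+2\rho^2$ and $2\abs b\le\frac1{2R^2}+\frac12+2\rho^2$, we have $\ell\ge\frac{\ddot\eta+\eta}{2R^2}$. Thus $\ell$ vanishes on $[-\mu,\mu]$ and is positive on the rest of the circle. As $\eta$ is convex near $[-\mu,\mu]$ and $\dot\eta^2\le C\eta$, we also have $\eta+\rho^2\le C\ell$.

Define the real vector fields
\[
X=\partial_t+P\partial_\zeta+\overline P\partial_{\overline\zeta},\qquad Y=\partial_\sigma+Q\partial_\zeta+\overline Q\partial_{\overline\zeta},\qquad Z=\Theta\partial_\zeta+\overline\Theta\partial_{\overline\zeta},
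\]
and write $\nabla_0=(X,Y)$ and $\Delta=X^2+Y^2$. Then
\begin{equation}\label{eq-logdelta}
X\log\delta=\Re P'=-\frac{\Im\zeta}R,\qquad Y\log\delta=\Re Q'=-\frac{\Re\zeta}R,\qquad Z\log\delta=\Re\Theta'-V,
\end{equation}
where
\begin{equation}\label{eq-V}
\delta V=\ell(1+\abs\zeta^2)+2\abs b\,\bigl|\zeta-b/\abs b\bigr|^2\asymp\ell+\abs{1-\zeta}^2 .
\end{equation}
It follows that $X$ and $Y$ are divergence free for $\mathfrak m$, and that $Z$ has divergence $2V$. The formulas also give
\begin{equation}\label{eq-small}
\abs P^2+|\dot P|^2+\abs Q^2+\abs\Theta\le C\delta V .
\end{equation}
The annulus $\mathcal A$ corresponds to $\{\abs t\le\mu,\ \zeta=1\}$. The functions $\nabla_0\log\delta$ and $\Delta\log\delta$ are smooth on $\overline M$, and
\begin{equation}\label{eq-onA}
X\log\delta=0,\quad Y\log\delta=-1,\quad\Delta\log\delta=0,\quad\Theta'=0\qquad\text{on }\mathcal A .
\end{equation}

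For an integer $\kappa\ge2$, let $\Hs$ be the space of $\phi\in L^2(\mathfrak m)$ such that $\delta^{-\kappa}\phi$ is holomorphic in $\zeta$. Set
\[
\nabla_1=X+i\kappa\Im P',\qquad\nabla_2=Y+i\kappa\Im Q',\qquad\Dc=\nabla_1+i\nabla_2,\qquad\Dc^*=-\nabla_1+i\nabla_2,
\]
and $\nabla=(\nabla_1,\nabla_2)$. The operators $\nabla_j$ are formally skew-adjoint. If $f$ is holomorphic in $\zeta$, then \eqref{eq-logdelta} gives
\begin{equation}\label{eq-conj}
\nabla_1(\delta^\kappa f)=\delta^\kappa(\partial_tf+Pf'+\kappa P'f),\qquad\nabla_2(\delta^\kappa f)=\delta^\kappa(\partial_\sigma f+Qf'+\kappa Q'f).
\end{equation}
Hence $i[\nabla_1,\nabla_2](\delta^\kappa f)=\delta^\kappa(\Theta f'+\kappa\Theta'f)$. On functions of the form $\delta^\kappa f$ we therefore have
\begin{equation}\label{eq-bochner}
\Dc\Dc^*=-\nabla_1^2-\nabla_2^2+K,\qquad\Dc^*\Dc=-\nabla_1^2-\nabla_2^2-K,
\end{equation}
where $K=Z+\kappa V+i\kappa\Im\Theta'$. Each of $\Dc$ and $\Dc^*$ forms an elliptic system together with $\partial_{\overline\zeta}$. We give both operators their maximal domains in $\Hs$.

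\begin{lemma}\label{lem-basic}
The operators $\Dc$ and $\Dc^*$ are Hilbert space adjoints of each other. If $\phi\in\operatorname{dom}\Dc^*$, then $\phi\in L^p(\mathfrak m)$ for $2\le p<\infty$.
\end{lemma}
\begin{proof}
Let $\Hs_0$ consist of the functions $\delta^\kappa f$, where $f$ is a polynomial in $\zeta$ with smooth coefficients. In the orthonormal basis of monomials, the parts of \eqref{eq-conj} that act in $\zeta$ are tridiagonal matrices with entries $O(n+1)$ in row $n$.

Multiply the $n$-th Taylor coefficient by $\psi(n/L)$, where $\psi\in\mathcal C_c^\infty(\mathbb R)$ equals $1$ near $0$. The commutators of this operation with $\Dc$ and $\Dc^*$ are uniformly bounded and tend strongly to $0$ as $L\to\infty$. Mollifying in $(t,\sigma)$ afterwards, we see that $\Hs_0$ is dense in both graph norms. This proves the first claim.

On $\Hs_0$, \eqref{eq-bochner} gives $\norm{\Dc^*\phi}_2^2=\norm{\nabla\phi}_2^2+(\kappa-1)\int V\abs\phi^2$. Let $n(t,\sigma)$ be the $L^2(\delta^{-2}dA)$ norm of $\phi(t,\sigma,\cdot)$. The gradient of $n$ is bounded by the same norm of $\nabla\phi$. Sobolev embedding on the two-torus gives $\norm n_{L^p}\le C(\norm\phi_2+\norm{\Dc^*\phi}_2)$. Finally $\abs\phi\le Cn$ by the mean value inequality, so $\int\abs\phi^p\le C\norm n_{L^p}^p$. The second claim follows by density.
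\end{proof}

\subsection{A length scale}
For $x\ge1$ and $y>0$ put $q(t)=x+y\ell(t)$, and define
\[
m_\pm(t)=\min\left\{\int_{\pm(r-t)>0}\bigl(\dot u^2+qu^2\bigr)dr:\ u(t)=1\right\},\qquad G(t;x,y)=\frac1{m_++m_-}.
\]
Thus $G$ is the diagonal of the Green function of $-\partial_t^2+q$ on the line. For $0\le\epsilon\le1$, define on $M$
\[
\tau_\epsilon=G\Bigl(t;\ 1+\frac{\abs{1-\zeta}^2}{\delta+\epsilon},\ \frac1{\delta+\epsilon}\Bigr),\qquad\tau=\tau_0 .
\]
We have $0<\tau_\epsilon\le\frac12$. If $\epsilon>0$, then $\tau_\epsilon$ is smooth and positive on $\overline M$.

\begin{lemma}\label{lem-tau}
The following hold with constants independent of $\epsilon$.

(a) $\abs{\nabla_0\log\tau_\epsilon}\le\tau_\epsilon^{-1}+C\sqrt{1+V}$ and $\abs{Z\log\tau_\epsilon}\le C(1+V)$.

(b) For $0<\theta<1$ there is $c_\theta>0$ such that $\tau_\epsilon^{-\theta}\Delta\tau_\epsilon^\theta\le-c_\theta\tau_\epsilon^{-2}+C_\theta(1+V)$.

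(c) If $0\le\psi\in\mathcal C_c^1(M)$, then $\int\tau^2V\psi\le C\int(\psi+\tau\abs{X\psi})$.

(d) The function $\log\tau$ is Lipschitz in $\zeta$ for the Poincar\'e metric, uniformly in $t$. If $t$ stays in a compact set where $\ell>0$, then $\tau\le C\sqrt\delta$.
\end{lemma}
\begin{proof}
The functions $m_\pm$ satisfy the Riccati equations $\dot m_\pm=\pm(m_\pm^2-q)$. Therefore
\begin{equation}\label{eq-G}
\dot G=\frac{m_--m_+}{m_-+m_+}\in(-1,1),\qquad\ddot G=2qG-\frac{1-\dot G^2}{2G}.
\end{equation}
Replace $x,y$ by complex numbers within $x/2$ and $y/2$ of them. The form that defines $m_\pm$ remains bounded and coercive for the original energy norm, with absolute constants. By the Lax--Milgram lemma, $m_\pm$ extends holomorphically to these parameters, and its modulus is at most a constant times its original value. Cauchy's estimates show that the derivatives of positive order of $\log G$ and of $\dot G$ with respect to $(\log x,\log y)$ are bounded.

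Now substitute $y=(\delta+\epsilon)^{-1}$ and $x=1+y\abs{1-\zeta}^2$. By \eqref{eq-small},
\[
\bigl|\nabla_0\abs{1-\zeta}^2\bigr|\le C\abs{1-\zeta}\sqrt{\delta V},\qquad\bigl|\Delta\abs{1-\zeta}^2\bigr|+\bigl|Z\abs{1-\zeta}^2\bigr|\le C\delta V .
\]
Together with \eqref{eq-logdelta}, this shows that both $u=\log x$ and $u=\log y$ satisfy
\[
\abs{\nabla_0u}^2+\abs{\Delta u}+\abs{Zu}\le C(1+V).
\]
The chain rule gives (a). With \eqref{eq-G}, it also gives
\[
\frac{\Delta\tau_\epsilon^\theta}{\tau_\epsilon^\theta}=2\theta q-\frac{\theta(1-\dot G^2)}{2G^2}-\frac{\theta(1-\theta)\dot G^2}{G^2}+O\Bigl(\frac{\sqrt{1+V}}G+1+V\Bigr).
\]
Since $q\le C(1+V)$ by \eqref{eq-V}, we obtain (b).

For (c), take $\epsilon=0$, so that $q\asymp1+V$. Let $T$ be $\dot G$, regarded as a function on $M$. Then $\abs T<1$ and
\[
XT=\ddot G+O(\sqrt{1+V})\ge c\tau V-C/\tau .
\]
Multiply by $\tau\psi$ and integrate by parts. This gives
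\[
c\int\tau^2V\psi\le\int\bigl(C\psi+\abs{X\tau}\psi+\tau\abs{X\psi}\bigr).
\]
By (a), $\abs{X\tau}\le C+\frac c2\tau^2V$, and (c) follows.

The first part of (d) holds because $\log\delta$ and $\log(\abs{1-\zeta}^2/\delta)$ are Lipschitz for the Poincar\'e metric. For the second part, $q\ge c/\delta$ on an interval of fixed length around $t$, so $m_\pm\ge c'\delta^{-1/2}$.
\end{proof}

\subsection{The main estimate}
Write $\norm\phi_{p,\beta}=\norm{\delta^{-\beta}\phi}_{L^p(\mathfrak m)}$.

\begin{proposition}\label{prop-model}
Let $1<p<\infty$ and $\abs\beta<\nu$, and let $\kappa$ be sufficiently large. Suppose that $\Phi,\phi,\gamma,e\in\Hs$ are smooth in $M$, that $\norm\gamma_{p,\beta}+\norm e_{p,\beta}<\infty$, and that
\begin{equation}\label{eq-system}
\Phi+\Dc^*\phi=\gamma,\qquad\Dc\Phi=e .
\end{equation}
Then
\[
\norm\Phi_{p,\beta}+\norm{\phi/\tau}_{p,\beta}\le C\bigl(\norm\gamma_{p,\beta}+\norm{\tau e}_{p,\beta}\bigr).
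\]
\end{proposition}

Finiteness of the left side is part of the conclusion. This matters, because on the worm a priori estimates do not imply regularity \cite{Ch2}.

Fix a smooth nondecreasing function $\chi_*$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $L\ge1$ let $\chi_L=\chi_*(L^{-1}\log\delta)$. By \eqref{eq-logdelta},
\begin{equation}\label{eq-cut}
\abs{\nabla_0\chi_L}+\abs{\Delta\chi_L}\le C/L,\qquad-C(1+V)/L\le Z\chi_L\le C/L .
\end{equation}

\begin{lemma}\label{lem-energy}
Let $p\ge2$, and let $\Phi,\phi,\gamma,e\in\Hs$ be smooth and satisfy \eqref{eq-system}. Let $h,\hat h>0$ be smooth on $M$. Put $w=h^{1-p}\hat h$ and
\[
U=\Bigl(\kappa-\frac2p\Bigr)V-\frac{\Delta h-Zh}{p'h}-\frac{\Delta\hat h+Z\hat h}{p\hat h}.
\]
Assume that $U$ is bounded below, that $\nabla_0\log\hat h$ is bounded, and that $\phi,\gamma,e\in L^p(w\,d\mathfrak m)$. Then
\[
\int U\abs\phi^pw\le C_p\int\Bigl(\abs\gamma^2+\abs\gamma\abs\phi\,|\nabla_0\log\hat h|+\abs e\abs\phi\Bigr)\abs\phi^{p-2}w .
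\]
\end{lemma}
\begin{proof}
By \eqref{eq-bochner} and \eqref{eq-system},
\[
(-\nabla_1^2-\nabla_2^2+K)\phi=\Dc\gamma-e .
\]
Put $f=\phi/h$ and $H=\chi_L\hat h$. We pair this equation with $\psi=Hf\abs f^{p-2}$. Integration by parts gives
\begin{align*}
\Re\int\nabla\phi\cdot\overline{\nabla\psi}&\ge\int hH\abs f^{p-2}\abs{\nabla f}^2-\int\abs f^p\Bigl(\frac{H\Delta h}{p'}+\frac{h\Delta H}p\Bigr),\\
\Re\int K\phi\,\overline\psi&=\int\abs f^p\Bigl(\Bigl(\kappa-\frac2p\Bigr)VhH+\frac{HZh}{p'}-\frac{hZH}p\Bigr),\\
\Bigl|\int\Dc\gamma\,\overline\psi\Bigr|&\le C_p\int\abs\gamma\bigl(H\abs f^{p-2}\abs{\nabla f}+\abs f^{p-1}\abs{\nabla_0H}\bigr).
\end{align*}
The term with $\abs{\nabla f}$ in the last line is absorbed by the first integral in the first line, at the cost of $C_p\int\abs\gamma^2\abs\phi^{p-2}w$. We obtain the asserted inequality with $\chi_LU$ in place of $U$, and with the extra terms
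\[
C_p\int\abs\gamma\abs\phi^{p-1}\abs{\nabla_0\chi_L}w+\frac1p\int\bigl(\Delta\chi_L+2\nabla_0\chi_L\cdot\nabla_0\log\hat h+Z\chi_L\bigr)\abs\phi^pw
\]
on the right. By \eqref{eq-cut} their sum is at most $O(1/L)$. Let $L\to\infty$ and use Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-model}]
In the first three steps $p\ge2$, and $\norm\cdot$ means $\norm\cdot_{p,\beta}$.

\emph{Step 1: the threshold.} Choose $\abs\beta<\nu_1<\nu$. Since $\nu_1\mu<\pi/2$, there is a smooth positive periodic function $c(t)$ equal to $\cos\nu_1t$ near $[-\mu,\mu]$.

Let $\Lambda=\lambda(\log\delta)$, where $\lambda(r)=r$ if $\beta\le0$, and $\lambda(r)=L\tanh(r/L)$ if $\beta>0$. In both cases $0<\lambda'\le1$ and $\abs{\lambda''}\le1/L$. Take
\[
h=c(t)e^{\beta\Lambda},\qquad\hat h=c(t)e^{-\beta\Lambda}.
\]
Then $w\asymp e^{-p\beta\Lambda}$. For each $L$ this function is bounded and is at most $\delta^{-p\beta}$. So $\phi\in L^p(w\,d\mathfrak m)$ by Lemma~\ref{lem-basic}, and the same holds for $\gamma$ and $e$ by hypothesis.

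A computation gives $U=(\kappa-\frac2p-\beta\lambda')V+U_0$, where
\[
U_0=-\frac{\ddot c}c-\beta^2\abs{\nabla_0\Lambda}^2-\Bigl(1-\frac2p\Bigr)\beta\Bigl(\Delta\Lambda+2\frac{\dot c}cX\Lambda\Bigr)+\beta\lambda'\Re\Theta' .
\]
The function $U_0$ is bounded independently of $L$ and $\kappa$. By \eqref{eq-onA}, for large $L$ we have $U_0\ge c_0:=\frac12(\nu_1^2-\beta^2)$ on a fixed neighborhood of $\mathcal A$. Outside this neighborhood $V$ has a positive lower bound, by \eqref{eq-V}. Hence $U\ge c_0$ on all of $M$ when $\kappa$ is large.

Lemma~\ref{lem-energy} and H\"older's inequality now bound $\phi$ in $L^p(w\,d\mathfrak m)$ uniformly in $L$. Letting $L\to\infty$, we get $\norm\phi<\infty$. Passing to the limit in the inequality of that lemma then gives
\begin{equation}\label{eq-step1}
\norm\phi^2\le C\bigl(\norm\gamma^2+\norm{\tau e}\norm{\phi/\tau}\bigr).
\end{equation}

\emph{Step 2: the gain of $\tau$.} For $\epsilon>0$ take
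\[
h=\tau_\epsilon^\theta\delta^\beta,\qquad\hat h=\tau_\epsilon^{1/2}\delta^{-\beta},\qquad\theta=1-\frac1{2(p-1)}\in[\tfrac12,1).
\]
Then $w=\tau_\epsilon^{2-p}\delta^{-p\beta}$. By \eqref{eq-logdelta} and Lemma~\ref{lem-tau}(a),(b), for large $\kappa$ we have
\[
U\ge c\tau_\epsilon^{-2}+V-C,\qquad|\nabla_0\log\hat h|^2\le C(\tau_\epsilon^{-2}+V),
\]
uniformly in $\epsilon$. Lemma~\ref{lem-energy} applies, because $\norm\phi<\infty$ and $\tau_\epsilon$ is smooth and positive on $\overline M$. After absorbing the term with $\nabla_0\log\hat h$ and using H\"older's inequality, we get
\[
\norm{\phi/\tau_\epsilon}^2\le C\bigl(\norm\phi^2+\norm\gamma^2+\norm{\tau_\epsilon e}\norm{\phi/\tau_\epsilon}\bigr).
\]
Letting $\epsilon\to0$ gives $\norm{\phi/\tau}\le C(\norm\phi+\norm\gamma+\norm{\tau e})<\infty$. With \eqref{eq-step1}, this yields
\begin{equation}\label{eq-step2}
\norm{\phi/\tau}\le C(\norm\gamma+\norm{\tau e}).
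\end{equation}

\emph{Step 3: the estimate for $\Phi$.} Fix an integer $N\ge p$. Let $w=\chi_L^N\delta^{-p\beta}$ and $\omega=\tau^2\chi_L^2w$, and consider the finite quantities
\[
I=\int\abs\Phi^pw,\qquad I_1=\int\tau^2V\chi_L\abs\Phi^pw,\qquad E=\int\omega\abs\Phi^{p-2}\abs{\nabla\Phi}^2 .
\]
By \eqref{eq-cut} and Lemma~\ref{lem-tau}(a),
\[
\omega\abs{\nabla_0\log\omega}^2+\abs{Z\omega}+V\omega\le C(1+\tau^2V\chi_L)w .
\]
By \eqref{eq-bochner}, $-(\nabla_1^2+\nabla_2^2)\Phi=K\Phi+\Dc^*e$. Pair this with $\omega\Phi\abs\Phi^{p-2}$, take real parts and integrate by parts. The Cauchy--Schwarz inequality gives
\[
E\le C(I+I_1+\norm{\tau e}^p).
\]
Lemma~\ref{lem-tau}(c) with $\psi=\chi_Lw\abs\Phi^p$ gives $I_1\le C(I+\sqrt{IE})$. Therefore $E\le C(I+\norm{\tau e}^p)$.

Now pair $\Phi=\gamma-\Dc^*\phi$ with $w\Phi\abs\Phi^{p-2}$. Since $w\chi_L^{-p}\le\delta^{-p\beta}$, we find
\begin{align*}
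I&\le\int\abs\gamma\abs\Phi^{p-1}w+C\int\frac{\abs\phi}{\tau\chi_L}\Bigl(\abs\Phi^{p-1}+\tau\chi_L\abs\Phi^{p-2}\abs{\nabla\Phi}\Bigr)w\\
&\le\norm\gamma I^{1-\frac1p}+C\norm{\phi/\tau}\Bigl(I^{1-\frac1p}+I^{\frac12-\frac1p}E^{\frac12}\Bigr).
\end{align*}
Hence $I^{1/p}\le C(\norm\gamma+\norm{\phi/\tau}+\norm{\tau e})$, uniformly in $L$. Let $L\to\infty$. With \eqref{eq-step2}, this proves the proposition for $p\ge2$.

\emph{Step 4: duality.} Let $p<2$. The case $p=2$, $\beta=0$, $\Phi=e=0$ gives $\norm\phi_2\le C\norm{\Dc^*\phi}_2$ on $\Hs_0$, hence on $\operatorname{dom}\Dc^*$. By the Lax--Milgram lemma, \eqref{eq-system} is therefore solvable in $\Hs$ for all data in $\Hs$.

Let $\Pi_\kappa$ be the orthogonal projection onto $\Hs$. It acts in $\zeta$ alone. Its kernel has modulus $c_\kappa(\cosh\varrho)^{-2\kappa}$, where $\varrho$ is the Poincar\'e distance. By Lemma~\ref{lem-tau}(d) and Schur's test, for large $\kappa$ the operator $\Pi_\kappa$ is bounded for the norms $\norm{\,\cdot\,}_{p',-\beta}$ and $\norm{\tau\,\cdot\,}_{p',-\beta}$.

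Given $\gamma_0,e_0\in\mathcal C_c^\infty(M)$, let $(\Phi_0,\phi_0)$ solve \eqref{eq-system} with data $(\Pi_\kappa\gamma_0,\Pi_\kappa e_0)$. This solution is smooth by ellipticity. Lemma~\ref{lem-basic} gives
\[
\langle\Phi,\gamma_0\rangle+\langle\phi,e_0\rangle=\langle\gamma,\Phi_0\rangle+\langle e,\phi_0\rangle .
\]
By the result for $(p',-\beta)$, the right side is bounded by
\[
C\bigl(\norm\gamma_{p,\beta}+\norm{\tau e}_{p,\beta}\bigr)\bigl(\norm{\gamma_0}_{p',-\beta}+\norm{\tau e_0}_{p',-\beta}\bigr).
\]
Taking the supremum over $\gamma_0$ and $e_0$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm-bdd}}\label{sec-main}

\subsection{Change of variables}
On the part $\abs t<a$ of $\W$, the original and the periodic functions $\eta$ agree. There we use the coordinates
\[
z_1=e^{it}(1-R\zeta),\qquad z_2=e^{(t+i\sigma)/2},\qquad\zeta\in\D .
\]
They are smooth up to $b\W$, and $d\asymp\delta$. We identify a function $f$ of $(z_1,z_2)$ with the function $\frac12e^{it}Rz_2f$ of $(t,\sigma,\zeta)$. This identification is unitary for the measure $dt\,d\sigma\,dA(\zeta)$.

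At fixed $z_1$ we have $\partial\zeta/\partial t=P+iQ$. So on functions holomorphic in $z_1$, the operator $\overline z_2\,\partial/\partial\overline z_2$ becomes
\[
Df=(\partial_t+i\partial_\sigma)f+((P+iQ)f)' .
\]
Checking on monomials shows that $f\mapsto(Pf)'$ and $f\mapsto(Qf)'$ are skew-symmetric in $A^2(\D)$. The formal adjoint of $D$ is therefore
\[
D^*v=(-\partial_t+i\partial_\sigma)v+((-P+iQ)v)' .
\]

Let $\Pi$ be the Bergman projection in the variable $\zeta$. From now on $[f]_{p,\beta}$ denotes the $L^p(dt\,d\sigma)$ norm, over $\abs t<a$, of the norm in (F5). We have
\begin{equation}\label{eq-Pi}
[\Pi g]_{p,s+1-2/p}\le C\norm g_{W^{s,p}(\W)} .
\end{equation}
For integer $s$ this follows from (F3) for the disc and Fubini's theorem. For other $s$ it follows by interpolation.

Let $g\in\mathcal C^\infty(\overline\W)$ and $F=\Bp g$. Take $\alpha=\alpha_1d\overline z_1+\alpha_2d\overline z_2$ as in (F2), and put $v=\Pi(\alpha_2/z_2)$. If $f$ is a polynomial in $\zeta$ with smooth coefficients compactly supported in $\abs t<a$, then
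\[
\langle g-F,f\rangle=\langle\alpha,\dbar f\rangle=\langle v,Df\rangle .
\]
Consequently
\begin{equation}\label{eq-Fv}
F+D^*v=\Pi g,\qquad DF=0 .
\end{equation}
The functions $F$ and $v$ are in $L^2$, and they are smooth in the interior by ellipticity. By (F2) they are smooth up to $\abs\zeta=1$ when $\mu<\abs t<a$.

Let $k$ be large, $\kappa=k+1$, and $Jf=\delta^{k+1}f^{(k)}$. For a quadratic polynomial $B$,
\[
(Bf)^{(k+1)}=Bf^{(k+1)}+\kappa B'f^{(k)}+\tbinom{k+1}2B''f^{(k-1)} .
\]
We have $(P+iQ)''=0$ and $(-P+iQ)''=-2i/R$. Let $\chi(t)\in\mathcal C_c^\infty(-a,a)$ equal $1$ near $[-\mu,\mu]$. By \eqref{eq-conj} and \eqref{eq-Fv}, the functions $\Phi=\chi JF$ and $\phi=\chi Jv$ solve \eqref{eq-system} on $M$, with
\begin{equation}\label{eq-data}
\gamma=\chi J\Pi g+\frac{ik(k+1)}R\,\chi\,\delta^{k+1}v^{(k-1)}-\dot\chi Jv,\qquad e=\dot\chi JF .
\end{equation}
All four functions lie in $\Hs$. By (F5), the middle term of $\gamma$ has $\norm\cdot_{p,\beta}$ norm at most $C[\chi v]_{p,\beta-1}$.

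\subsection{Regularity for smooth data}

\begin{lemma}\label{lem-smooth}
If $g\in\mathcal C^\infty(\overline\W)$, then $[\chi F]_{p,\beta}+[\chi v]_{p,\beta}<\infty$ for all $1<p<\infty$ and $\beta<\nu$.
\end{lemma}
\begin{proof}
We first check that $[\chi v]_{p,-1}<\infty$. For $p\le2$ this holds because $v\in L^2\subset L^p$ and $1-\frac2p>-1$. For $p>2$, Lemma~\ref{lem-basic} applied to $\phi$ gives even $[\chi v]_{p,0}<\infty$.

Now let $0\le\beta<\nu$, and suppose that $[\chi v]_{p,\beta-1}<\infty$. All terms of \eqref{eq-data}, other than the middle term of $\gamma$, are $O(\delta^{k+1})$. So for large $k$ Proposition~\ref{prop-model} applies, and it gives $[\chi F]_{p,\beta}+[\chi v]_{p,\beta}<\infty$. Starting from $\beta=0$, we reach any $\beta<\nu$ in finitely many steps.
\end{proof}

\subsection{A weak estimate}
For the rest of this section, fix $s$ and $p$ such that $\beta=s+1-\frac2p$ satisfies $\abs\beta<\nu$. Let $g\in\mathcal C^\infty(\overline\W)$ satisfy $\norm g_{W^{s,p}}\le1$. All constants will be independent of $g$.

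\begin{lemma}\label{lem-weak}
There is an $m$ such that
\begin{equation}\label{eq-weak}
\abs{\langle g-F,f\rangle}\le C\norm{\dbar f}_{\mathcal C^m(\overline\W)}
\end{equation}
whenever $f\in L^2(\W)$ and $\dbar f$ is smooth on $\overline\W$. Moreover there is an $m_1$ such that $\abs F\le Cd^{-m_1}$ on $\W$, and such that $\norm{\delta^{m_1}v}_{L^p(\abs t<a')}\le C_{a'}$ for each $a'<a$.
\end{lemma}
\begin{proof}
For a fixed $f\in\mathcal C^\infty(\overline\W)$ we have
\[
\langle g-F,f\rangle=\langle g,f-(1-\chi)\Bp f\rangle-\langle\Pi g,\chi\Bp f\rangle .
\]
The function $(1-\chi)\Bp f$ is bounded, by (F2). Since $-\beta<\nu$, Lemma~\ref{lem-smooth} gives $[\chi\Bp f]_{p',-\beta}<\infty$. By (F5) and \eqref{eq-Pi}, the right side is bounded uniformly in $g$.

The Banach--Steinhaus theorem on the Fr\'echet space $\mathcal C^\infty(\overline\W)$ now gives $\abs{\langle g-F,f\rangle}\le C\norm f_{\mathcal C^{m_0}}$ for some $m_0$. For $f\in L^2$ the left side depends only on $\dbar f$. So (F2) and the open mapping theorem give \eqref{eq-weak}.

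Let $f$ be a radial bump function of integral one, supported in the ball of radius $d(z)/2$ about $z$. The mean value property and \eqref{eq-weak} give the bound on $F(z)$.

Finally, let $\psi$ be a test function supported in $\W\cap\{\abs t<a\}$. The form $(\Pi\psi)\,d\overline z_2/\overline z_2$ is $\dbar$-closed and smooth on $\overline\W$, so it equals $\dbar f$ for a smooth $f$. Then
\[
\abs{\langle v,\psi\rangle}=|\langle\alpha,\dbar f\rangle|=\abs{\langle g-F,f\rangle}\le C\norm\psi_{\mathcal C^{m+2}} .
\]
Thus $v$ is bounded as a distribution of fixed order. It solves the elliptic system $\partial_{\overline\zeta}v=0$, $D^*v=\Pi g-F$. Interior $L^p$ estimates on balls of radius comparable to $\delta$ lose only a fixed power of $\delta$. They give the bound on $v$, after $m_1$ is enlarged.
\end{proof}

\subsection{The estimate near the annulus}
Fix $k>s$ large enough for Proposition~\ref{prop-model}. Its hypotheses hold by Lemma~\ref{lem-smooth}. So $S=\norm\Phi_{p,\beta}+\norm{\phi/\tau}_{p,\beta}$ is finite, and by \eqref{eq-Pi} and \eqref{eq-data},
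\begin{equation}\label{eq-S}
S\le C\Bigl(1+[\chi v]_{p,\beta-1}+\norm{\dot\chi Jv}_{p,\beta}+\norm{\tau\dot\chi JF}_{p,\beta}\Bigr).
\end{equation}
Let $\epsilon>0$. By (F5), Lemma~\ref{lem-weak} and Cauchy's estimates,
\[
[\chi v]_{p,\beta-1}\le C\bigl(1+\norm{\delta\phi}_{p,\beta}\bigr)\le\epsilon S+C_\epsilon .
\]

We now take $\chi=\chi_0^N$, where $\chi_0\ge0$ is a cutoff of the same kind. On the support of $\dot\chi_0$ we have $\tau\le C\sqrt\delta$, by Lemma~\ref{lem-tau}(d). On this support, Young's inequality therefore gives
\[
\abs{\dot\chi}\le\epsilon\,\chi/\tau+C_\epsilon\,\delta^{(N-1)/2}.
\]
If $N$ is large, Lemma~\ref{lem-weak} and Cauchy's estimates show that the last two terms of \eqref{eq-S} add up to at most $\epsilon S+C_\epsilon$. Choosing $\epsilon$ small, we obtain $S\le C$.

Thus $d^{k-s}\partial_{z_1}^kF$ is bounded in $L^p$ over the set where $\chi=1$. Choose $a_1>\mu$ such that $\chi=1$ near $[-a_1,a_1]$. Let $\partial^\gamma$ be any holomorphic derivative of order at most $k$. By Cauchy's estimates, $d^{2k-s}\partial_{z_1}^k\partial^\gamma F$ is bounded in $L^p(\abs t<a_1)$. Apply (F5) to $\partial^\gamma F$ on each slice, and bound the interior term by Lemma~\ref{lem-weak}. We get
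\begin{equation}\label{eq-near}
\sum_{\abs\gamma\le k}\norm{d^{k-s}\partial^\gamma F}_{L^p(\W\cap\{\abs t<a_1\})}\le C .
\end{equation}

\subsection{The estimate away from the annulus}
Let $z^0\in b\W\setminus\mathcal A$. Choose a smoothly bounded strongly pseudoconvex domain $U\subset\W$ that coincides with $\W$ near $z^0$. Choose a cutoff $\vartheta$ which equals $1$ near $z^0$ and is supported where the two domains coincide. Write $K_z=K_U(\cdot,z)$. For $z\in U$, the reproducing property gives
\[
F(z)=\Bp_U(\vartheta g)(z)-\langle g-F,\vartheta K_z\rangle_\W+\langle F,(1-\vartheta)K_z\rangle_U .
\]
The first term is bounded in $W^{s,p}(U)$ by (F3).

For $z$ near $z^0$, (F3) also shows that $\dbar(\vartheta K_z)=K_z\dbar\vartheta$ and $(1-\vartheta)K_z$ have bounded derivatives of all orders in both variables. So all $z$-derivatives of the second term are bounded near $z^0$, by \eqref{eq-weak}. The same holds for the third term, by (F4) and the bound on $F$ in Lemma~\ref{lem-weak}.

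By (F1) on $U$, the sum in \eqref{eq-near} is therefore also bounded when the norms are taken over a neighborhood of $z^0$ in $\W$. Finitely many such neighborhoods cover $b\W\cap\{\abs t\ge a_1\}$. On compact subsets of $\W$ we use Lemma~\ref{lem-weak}. By (F1) on $\W$, we conclude that $\norm F_{W^{s,p}(\W)}\le C$. \qed

\section{Proof of Corollary~\ref{cor}}\label{sec-cor}
Parts (a) and (b) are the cases $s=0$ and $p=2$ of Theorems~\ref{thm-bdd} and~\ref{thm-unbdd}. For (c), let the interval be $(p_0',p_0)$ with $2<p_0\le\infty$. Choose $\mu$ so that $\nu=1-2/p_0$, and apply (a). \qed

\end{document}
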